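\documentclass[11pt]{amsart}
\usepackage{amssymb}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\B}{\mathbb B^n}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}

\begin{document}

\title[HARTOGS EXTENSION AND CONVEX ENDS]{HARTOGS EXTENSION OF SECTIONS OF LINE BUNDLES AND CONVEX ENDS OF COMPLEX HYPERBOLIC MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a torsion-free discrete group of automorphisms of the ball in $\mathbb C^n$, $n\geq 2$. We prove that if the thick part of the quotient has a convex end, then $\Gamma$ is geometrically finite and its domain of discontinuity is connected. This was conjectured by M.~Kapovich, and it contains the missing case $n=2$ of a theorem of Burns. The main step bounds the volume, modulo $\Gamma$, of an invariant convex set by the volume of a shell around it, with a constant depending only on $n$. The method also applies to strictly pseudoconvex domains in complete K\"ahler manifolds.
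\end{abstract}

\maketitle

\section{Introduction}
Let $\B$ be the unit ball in $\mathbb C^n$ with its complex hyperbolic distance $d$, normalized so that the sectional curvatures lie in $[-4,-1]$. Let $\Gamma$ be a discrete subgroup of the automorphism group $PU(n,1)$. We prove that for $n\geq 2$ a single convex end of $M:=\B/\Gamma$ controls the volume of everything that lies behind it. We then deduce that one such end forces geometrical finiteness. The group is not assumed to be finitely generated.

Let us fix the terminology. The limit set $\Lambda\subset\partial\B$ is the set of accumulation points of an orbit, and $\Omega:=\partial\B\setminus\Lambda$ is the domain of discontinuity. The action of $\Gamma$ on $\B\cup\Omega$ is properly discontinuous. The group is non-elementary if $\Lambda$ has more than two points. In that case $C_\Lambda\subset\B$ denotes the closed convex hull of $\Lambda$, and $C_\Lambda/\Gamma$ is the convex core of $M$. Convexity always refers to the geodesics of $d$.

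\begin{definition}
A non-elementary torsion-free group $\Gamma$ is geometrically finite if the unit neighborhood of the convex core has finite volume.
\end{definition}

By Bowditch \cite{Bowditch} this agrees with the other usual definitions. Elementary groups are geometrically finite, and for $n\geq 2$ they have connected $\Omega$, so we leave them aside.

\begin{definition}
Let $\Gamma$ be non-elementary and torsion-free, and fix $\epsilon>0$ below the Margulis constant of $\B$. A point $x\in\B$ is thick if $d(x,\gamma x)\geq\epsilon$ for all $\gamma\in\Gamma\setminus\{1\}$, and thin otherwise. The thick points project onto the thick part $M_{\geq\epsilon}$ of $M$. We say that $M_{\geq\epsilon}$ has a convex end if, for some compact set $K$, the set $M_{\geq\epsilon}\setminus K$ has an unbounded connected component which is disjoint from the convex core.
\end{definition}

\begin{definition}
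Let $\Gamma$ be non-elementary, let $\Omega_0$ be a component of $\Omega$ with stabilizer $\Gamma_0$, and let $E_0$ be the component of $\B\setminus C_\Lambda$ adjacent to $\Omega_0$. The shell volume of $\Omega_0$ is
$$
v(\Omega_0):=\vol\big(\{x\in E_0:\ 1<d(x,C_\Lambda)<2\}/\Gamma_0\big).
$$
\end{definition}

The shell volume is finite when $\Omega_0/\Gamma_0$ is compact. For that situation the following result was announced by Burns. A proof was published by Napier and Ramachandran \cite[\S 4]{NR}; see also \cite{Kapovich}.

\begin{theorem}\label{Burns}
Let $n\geq 3$ and let $\Gamma\subset PU(n,1)$ be discrete and torsion-free. If $\Omega/\Gamma$ has a compact component, then $\Omega/\Gamma$ is connected and $\Gamma$ is geometrically finite.
\end{theorem}

Kapovich \cite{Kapovich} conjectured that the restriction to $n\geq 3$ is unnecessary, and that a convex end of the thick part is enough. The second point allows the end to run into cusps. Our first theorem confirms the conjecture.

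\begin{theorem}\label{conjecture}
Let $n\geq 2$ and let $\Gamma\subset PU(n,1)$ be discrete, torsion-free and non-elementary. If $M_{\geq\epsilon}$ has a convex end, then $\Gamma$ is geometrically finite and $\Omega$ is connected.
\end{theorem}

It is obtained from two quantitative statements, in which torsion is allowed.

\begin{theorem}\label{inequality}
For every $n\geq 2$ there is a constant $c_n$ with the following property. Let $\Gamma\subset PU(n,1)$ be any discrete group, let $C\neq\B$ be a nonempty closed convex $\Gamma$-invariant set, and put $\rho:=d(\cdot,C)$. Then
$$
\vol\big(\{\rho\leq 1\}/\Gamma\big)\leq c_n\,\vol\big(\{1<\rho<2\}/\Gamma\big).
$$
\end{theorem}

\begin{theorem}\label{component}
Let $n\geq 2$ and let $\Gamma\subset PU(n,1)$ be discrete and non-elementary. Suppose that $\Omega$ has a component $\Omega_0$ with $v(\Omega_0)<\infty$. Then $\Omega=\Omega_0$, and the unit neighborhood of the convex core has volume at most $c_nv(\Omega_0)$. In particular Theorem \ref{Burns} holds for $n=2$.
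\end{theorem}

The proof of Theorem \ref{Burns} in \cite{NR} fills in the compact boundary component by Rossi's theorem \cite{Rossi}. It then bounds the volume by counting $L^2$ pluricanonical forms, in the manner of Nadel and Tsuji \cite{NT}. Rossi's theorem is false in dimension two. For $n=2$ the conclusion was known under the additional assumption that the boundary component is embeddable; see Marinescu--Dinh \cite{MD} and Marinescu--Yeganefar \cite{MY}. The use of holomorphic extension to show that a pseudoconvex boundary is connected goes back to Kohn and Rossi \cite{KR}. As far as we know, Theorems \ref{conjecture}--\ref{component} are new in every dimension $n\geq 2$.

Our argument has some resemblance to the method by which Forn\ae ss, Sibony and Wold \cite{FSW} extend line bundles from a set $\{\rho>c\}$. They work locally at a level set, combining Hartogs' phenomenon with the $\overline\partial$-equation, and they obtain convexity properties of distance functions by comparison with explicit functions at a point of contact. Their extension of bundles requires three positive eigenvalues of the Levi form. Sections, which they extend in order to prove uniqueness, require only two. Here a positive line bundle is given in advance, so only its sections have to cross the level set, and dimension two becomes accessible.

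We have no exhaustion function behind the convex boundary, so we cannot pass from one level set to the next. We cross a single level set instead, with a uniform estimate, and conclude by a count of dimensions. The dimension is Atiyah's $\Gamma$-dimension \cite{Atiyah}, which Gromov, Henkin and Shubin \cite{GHS} applied to coverings of pseudoconvex manifolds. It lets us work in the ball, where neither cusps nor torsion affect the estimates. No filling theorem is used.

Section 5 contains examples concerning the hypotheses. The last section treats domains with compact strictly pseudoconvex boundary in general complete K\"ahler manifolds.

We do not know whether a similar uniformity holds for the critical exponent. Is the exponent of a convex cocompact subgroup of infinite covolume in $PU(n,1)$, $n\geq 2$, bounded away from $2n$? This gap problem is discussed in \cite{Kapovich}. Theorem \ref{inequality} concerns convex sets only, and does not answer it.

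\section{Extension of sections across convex hypersurfaces}

We first set up the spaces of sections. Let $(X,\omega)$ be a connected complete K\"ahler manifold of dimension $n$. Let $L$ be a Hermitian holomorphic line bundle on $X$ whose curvature satisfies
\begin{equation}\label{positive}
i\Theta(L)\geq\omega,
\end{equation}
and put $F:=K_X\otimes L$. The norm of $L^2(X,F)$ is written $\|\cdot\|$. For a Borel set $A$ we write $\one_A$ for multiplication by its characteristic function.

For an open set $E\subset X$, let $H(E)\subset L^2(X,F)$ be the closed subspace of sections which are holomorphic on $E$ and vanish outside $E$. Let $P_E$ be the orthogonal projection onto $H(E)$. If $(s_j)$ is an orthonormal basis of $H(E)$, the Bergman density of $E$ is
$$
b_E(x):=\sum_j|s_j(x)|^2=\sup\{|s(x)|^2:\ s\in H(E),\ \|s\|\leq 1\},\qquad x\in E.
$$

When $X=\B$ we always take $L=K_X$ with the induced metric, which satisfies \eqref{positive}. The group $PU(n,1)$ then acts isometrically on $F=K_X^{\otimes 2}$, so $b_X$ is constant. The frame
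$$
\mathbf e:=(dz_1\wedge\dots\wedge dz_n)^{\otimes 2}
$$
belongs to $H(\B)$, because $|\mathbf e|^2dV$ is a constant multiple of $(1-|z|^2)^{n+1}$ times Lebesgue measure. Hence
\begin{equation}\label{alpha}
b_{\B}\equiv\alpha_n>0.
\end{equation}

Hartogs' phenomenon enters through the following statement: on the outside of a convex set, the Bergman density stays bounded up to the boundary.

\begin{theorem}\label{hartogs}
For $n\geq 2$ there is a constant $\beta_n$ such that the following holds. Let $C\subset\B$ be nonempty, closed and convex, let $\rho=d(\cdot,C)$, and let $E=\{\rho>1\}$. Then $b_E\leq\beta_n$ on $\{1<\rho<2\}$.
\end{theorem}

\begin{remark}
This is the only step in the proofs of Theorems \ref{conjecture}--\ref{component} which needs $n\geq 2$. For $n=1$ the density $b_E$ is not even integrable near $\{\rho=1\}$.
\end{remark}

The function $\rho$ need not be of class $\mathcal C^2$, so we compare it with an explicit one. Recall that the geodesics through the origin are straight segments, that angles at the origin are Euclidean, and that $\sinh d(0,z)=|z|/\sqrt{1-|z|^2}$.

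\begin{lemma}\label{comparison}
If $C\subset\{\re z_1\leq 0\}$, then
$$
\sinh\rho(z)\geq g(z):=\frac{\re z_1}{\sqrt{1-|z|^2}},\qquad z\in\B.
$$
\end{lemma}

\begin{proof}
We may assume that $\re z_1=|z|\cos\theta$ with $0\leq\theta<\pi/2$. Put $R=d(0,z)$, so that $g(z)=\sinh R\cos\theta$. We must show that $\sinh d(z,w)\geq g(z)$ for $w\in C$. This is clear for $w=0$.

For $w\neq 0$ the angle $\phi$ at the origin between $z$ and $w$ is at least $\pi/2-\theta$. The curvature is at most $-1$. By hinge comparison, $d(z,w)$ is at least the third side of the triangle in the hyperbolic plane of curvature $-1$ with sides $R$ and $d(0,w)$ enclosing the angle $\phi$. If $\phi\geq\pi/2$ this gives $d(z,w)\geq R$. If $\phi\leq\pi/2$ it gives $\sinh d(z,w)\geq\sinh R\sin\phi\geq\sinh R\cos\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hartogs}]
Let $1<\rho(x)<2$. After an automorphism, the point of $C$ nearest to $x$ is the origin, and $x=(r,0,\dots,0)$ with $r=\tanh\rho(x)$. A segment of $C$ issuing from the origin makes an angle at least $\pi/2$ with $[0,x]$. So $C\subset\{\re z_1\leq 0\}$, and by Lemma \ref{comparison} the set $E$ contains the fixed open set
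$$
E_*:=\{z\in\B:\ g(z)>\sinh 1\}.
$$

Consider the disc $\zeta\mapsto(r,\zeta,0,\dots,0)$, $|\zeta|\leq 1/5$. It lies in $\B$, since $\tanh^2 2+1/25<1$. On this disc
$$
g=\frac{r}{\sqrt{1-r^2-|\zeta|^2}}\geq\frac{r}{\sqrt{1-r^2}}=\sinh\rho(x),
$$
with strict inequality for $\zeta\neq 0$. Thus the disc lies in $E_*$. The same formula shows that
$$
Y:=\{(t,\zeta,0,\dots,0):\ \tanh 1\leq t\leq\tanh 2,\ |\zeta|=1/5\}
$$
is a compact subset of $E_*$. It contains the boundary of the disc and is independent of $x$ and $C$.

Write $s\in H(E)$ as $s=f\mathbf e$. By the maximum principle on the disc, and the mean value inequality on a fixed compact neighborhood of $Y$ in $E_*$,
$$
|f(x)|\leq\max_Y|f|\leq c\|s\|,
$$
where $c$ depends only on $n$. Since $|\mathbf e|$ is bounded on $\{|z|\leq\tanh 2\}$, the theorem follows.
\end{proof}

To pass from $E$ to all of $X$ we use the $L^2$ estimate of Andreotti--Vesentini and H\"ormander, in the form given by Demailly \cite{Demailly}.

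\begin{theorem}\label{dbar}
Let $X$ be complete K\"ahler and assume \eqref{positive}. For every square integrable $\overline\partial$-closed $(0,1)$-form $\eta$ with values in $F=K_X\otimes L$, there is $u\in L^2(X,F)$ with $\overline\partial u=\eta$ and $\|u\|\leq\|\eta\|$.
\end{theorem}

\begin{lemma}\label{approximate}
Let $Z\subset E$ be open subsets of $X$. Suppose that there is a Lipschitz function $\chi:X\to[0,1]$, with support in $E$, such that $\chi=1$ on $E\setminus Z$. Then
\begin{equation}\label{almost}
\|s-P_Xs\|\leq a\,\|\one_Zs\|\qquad\mbox{for all } s\in H(E),
\end{equation}
where $a\geq 1$ depends only on the Lipschitz constant of $\chi$.
\end{lemma}

\begin{proof}
The form $\overline\partial(\chi s)=\overline\partial\chi\wedge s$ is $\overline\partial$-closed on $X$, and it vanishes almost everywhere outside $Z$. So its norm is at most $a'\|\one_Zs\|$, with $a'$ depending only on the Lipschitz constant. Let $u$ be the solution given by Theorem \ref{dbar}. Then $\chi s-u\in H(X)$, and therefore
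$$
\|s-P_Xs\|\leq\|s-\chi s\|+\|u\|\leq(1+a')\|\one_Zs\|. \qedhere
$$
\end{proof}

\section{Proofs of Theorems \ref{inequality} and \ref{component}}

We want to bound the number of global sections which live outside $E$. By \eqref{almost}, a section on $E$ with little mass on $Z$ is close to a global section. The integral of $b_E$ over $Z$ bounds the number of remaining sections on $E$. A global section is determined by its restriction to $E$, so the same integral bounds the number of remaining global sections.

To make this precise, let $X,L,F$ be as in Section 2. Let $\Gamma$ be a countable group acting effectively and properly discontinuously on $X$ by holomorphic isometries. Assume that the action lifts to a holomorphic isometric action on $L$. Choose a Borel set $D$ whose translates partition $X$ up to a null set. For an invariant set $A$, an integral over $A/\Gamma$ means the integral over $A\cap D$.

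Let $\mathcal A$ be the algebra of bounded operators on $L^2(X,F)$ which commute with $\Gamma$. It is closed under adjoints, spectral projections and polar decomposition. Following \cite{Atiyah}, for $T\in\mathcal A$ with $T\geq 0$ we put
$$
\tau(T):=\tr(\one_DT\one_D)\in[0,\infty].
$$
This is additive and monotone in $T$.

\begin{lemma}\label{trace}
The following hold.
\begin{itemize}
\item[(1)] $\tau(T^*T)=\tau(TT^*)$ for every $T\in\mathcal A$.
\item[(2)] If $E$ is open, $A\subset E$ is Borel, and both are invariant, then
$$
\tau(P_E\one_AP_E)=\tau(\one_AP_E\one_A)=\int_{A/\Gamma}b_E\,dV.
$$
\item[(3)] Let $P,Q\in\mathcal A$ be orthogonal projections. If some $T\in\mathcal A$ maps the range of $P$ injectively into the range of $Q$, then $\tau(P)\leq\tau(Q)$.
\end{itemize}
\end{lemma}

\begin{proof}
In terms of Hilbert--Schmidt norms,
$$
\tau(T^*T)=\sum_{\gamma\in\Gamma}\|\one_{\gamma D}T\one_D\|_{HS}^2
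=\sum_{\gamma\in\Gamma}\|\one_DT\one_{\gamma^{-1}D}\|_{HS}^2=\tau(TT^*).
$$
This is (1). The first equality in (2) is (1) for $T=\one_AP_E$. For the second, the trace of $\one_{A\cap D}P_E\one_{A\cap D}$ is $\sum_j\|\one_{A\cap D}s_j\|^2$. For (3), the partial isometry $U$ in the polar decomposition of $TP$ satisfies $U^*U=P$ and $UU^*\leq Q$, and we apply (1).
\end{proof}

\begin{proposition}\label{counting}
Let $Z\subset E$ be invariant open subsets of $X$, with $E\neq\emptyset$, for which \eqref{almost} holds. Then
$$
\int_{(X\setminus E)/\Gamma}b_X\,dV\leq 8a^2\int_{Z/\Gamma}b_E\,dV.
$$
\end{proposition}

\begin{proof}
Put $A=X\setminus E$ and $I=\int_{Z/\Gamma}b_E\,dV$. We define four invariant closed subspaces $H_0,\dots,H_3$ of $L^2(X,F)$, and denote their orthogonal projections by $Q_0,\dots,Q_3$.

Let $T=P_E\one_ZP_E$, so that $\tau(T)=I$. Let $H_1\subset H(E)$ be the spectral subspace of $T$ for the interval $(1/(4a^2),\infty)$, and let $H_0$ be its orthogonal complement in $H(E)$. Since $Q_1\leq 4a^2T$,
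\begin{equation}\label{few}
\tau(Q_1)\leq 4a^2I.
\end{equation}
For $s\in H_0$ we have $\|\one_Zs\|^2=\langle Ts,s\rangle\leq\|s\|^2/(4a^2)$. So \eqref{almost} gives
$$
\|P_Xs\|\geq\tfrac12\|s\|,\qquad s\in H_0.
$$
Hence $H_2:=P_XH_0$ is closed, and $P_X:H_0\to H_2$ is invertible. Let $H_3$ be the orthogonal complement of $H_2$ in $H(X)$. Then $P_X=Q_2+Q_3$, and Lemma \ref{trace} gives
\begin{equation}\label{split}
\int_{A/\Gamma}b_X\,dV=\tau(\one_AP_X\one_A)=\tau(Q_2\one_AQ_2)+\tau(Q_3\one_AQ_3).
\end{equation}

We estimate the first term. Let $S\in\mathcal A$ be the inverse of $P_X:H_0\to H_2$ on $H_2$, and zero on $H_2^\perp$. Its norm is at most $2$ and its range lies in $H(E)$, so $SS^*\leq 4P_E$. Let $f\in H_2$ and $s=Sf$. Since $s$ vanishes on $A$, \eqref{almost} gives
$$
\|\one_Af\|=\|\one_A(P_Xs-s)\|\leq a\|\one_ZSf\|.
$$
In other words $Q_2\one_AQ_2\leq a^2S^*\one_ZS$. By Lemma \ref{trace},
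$$
\tau(Q_2\one_AQ_2)\leq a^2\tau(\one_ZSS^*\one_Z)\leq 4a^2\tau(\one_ZP_E\one_Z)=4a^2I.
$$

For the second term, let $f\in H_3$ and $s\in H_0$. Then
$$
\langle\one_Ef,s\rangle=\langle f,s\rangle=\langle f,P_Xs\rangle=0.
$$
As $\one_Ef\in H(E)$, this shows that $\one_E$ maps $H_3$ into $H_1$. It does so injectively by the identity principle, because $X$ is connected and $E$ is open and nonempty. By Lemma \ref{trace}(3) and \eqref{few},
$$
\tau(Q_3\one_AQ_3)\leq\tau(Q_3)\leq\tau(Q_1)\leq 4a^2I.
$$
Inserting the two estimates in \eqref{split} proves the proposition.
\end{proof}

Note that the left hand side was not assumed to be finite.

\begin{proof}[Proof of Theorem \ref{inequality}]
Let $X=\B$, $E=\{\rho>1\}$ and $Z=\{1<\rho<2\}$. A shortest segment from $C$ to a point outside $C$ continues to a geodesic ray along which $\rho$ equals arc length. So $E\neq\emptyset$. The function
$$
\chi=\min\{1,\max\{0,3\rho-4\}\}
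$$
is $3$-Lipschitz and satisfies the assumptions of Lemma \ref{approximate}. Thus \eqref{almost} holds with a constant $a$ independent of $C$ and $\Gamma$. By \eqref{alpha}, Proposition \ref{counting} and Theorem \ref{hartogs},
$$
\alpha_n\vol\big(\{\rho\leq 1\}/\Gamma\big)\leq 8a^2\beta_n\vol(Z/\Gamma). \qedhere
$$
\end{proof}

From here to the end of Section 4, $\Gamma$ is non-elementary, $C=C_\Lambda$ and $\rho=d(\cdot,C)$. Let $\pi:\B\to C$ be the nearest point projection. We use the following standard properties of convex hulls in pinched negative curvature; see \cite{Anderson} and \cite[\S 2]{Bowditch}.
\begin{itemize}
\item[(H1)] The set of accumulation points of $C$ in $\partial\B$ is $\Lambda$. Every point of $C$ is within a uniform distance of a geodesic with both endpoints in $\Lambda$.
\item[(H2)] The map $\pi$ extends continuously to the closed ball. It is the identity on $\Lambda$ and maps $\Omega$ into $C$. For $\xi\in\Omega$, the function $\rho$ equals arc length on the ray $[\pi(\xi),\xi)$, which we call a normal ray.
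\item[(H3)] Each point $y\in\B\setminus C$ lies on exactly one normal ray. If $e(y)\in\Omega$ is its endpoint, then $(e,\rho)$ extends to an equivariant homeomorphism $(\B\cup\Omega)\setminus C\to\Omega\times(0,\infty]$.
\end{itemize}
In particular, the component of $\B\setminus C$ adjacent to $\Omega_0$ is $E_0=\{y\in\B\setminus C:\ e(y)\in\Omega_0\}$, and its stabilizer is $\Gamma_0$.

\begin{proof}[Proof of Theorem \ref{component}]
Put $C_0=\B\setminus E_0$. This is a closed $\Gamma_0$-invariant set containing $C$, and the boundary of $E_0$ in $\B$ lies in $C$.

The set $C_0$ is convex. Otherwise some geodesic segment with endpoints in $C_0$ would contain an open subsegment in $E_0$ with endpoints in $C$, against the convexity of $C$. Moreover $d(\cdot,C_0)=\rho$ on $E_0$, because every path from $E_0$ to $C_0$ meets $C$. Theorem \ref{inequality}, applied to $\Gamma_0$ and $C_0$, gives
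\begin{equation}\label{finite}
\vol\big(\{d(\cdot,C_0)\leq 1\}/\Gamma_0\big)\leq c_nv(\Omega_0)<\infty.
\end{equation}

Suppose that there is a point $\xi\in\Omega\setminus\Omega_0$. By (H3), $\xi$ has a compact neighborhood $V$ in $\B\cup\Omega$ with $V\cap\B\subset C_0$. The set $V\cap\B$ has infinite volume and meets only finitely many of its translates. Hence $C_0/\Gamma_0$ has infinite volume, contradicting \eqref{finite}.

Therefore $\Omega=\Omega_0$, $\Gamma_0=\Gamma$ and $C_0=C$, and \eqref{finite} is the required bound. Finally, a compact component of $\Omega/\Gamma$ has the form $\Omega_0/\Gamma_0$, and then $v(\Omega_0)<\infty$ by (H3).
\end{proof}

\section{Proof of Theorem \ref{conjecture}}

In this section $\Gamma$ is torsion-free. We have to find a component of $\Omega$ with finite shell volume.

By the Margulis lemma, see \cite[\S 3.5]{Bowditch}, a component $T$ of the thin set in $\B$ has an elementary stabilizer $\Gamma_T$. This group contains every element which moves some point of $T$ by less than $\epsilon$. There are two cases. If $T$ is a \emph{tube}, its image in $M$ is bounded. If $T$ is a \emph{cusp}, the nontrivial elements of $\Gamma_T$ are parabolic. They fix a common point $p\in\Lambda$ and preserve each horosphere at $p$.

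The boundary points of $T$ in $\B$ are thick. By discreteness, a compact subset of $\B$ meets the closures of only finitely many components.

\begin{lemma}\label{thick}
The following hold.
\begin{itemize}
\item[(1)] The thin set does not accumulate at any point of $\Omega$.
\item[(2)] A cusp with fixed point $p$ does not accumulate at any point of $\partial\B\setminus\{p\}$.
\item[(3)] If a point of a normal ray is thick, then so are all later points of the ray.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $y_k\to\xi\in\Omega$ and $d(y_k,\gamma_ky_k)<\epsilon$ with $\gamma_k\neq 1$. Then $\gamma_ky_k\to\xi$. By proper discontinuity the $\gamma_k$ take finitely many values, so one of them fixes $\xi$. But the stabilizer of $\xi$ is finite, hence trivial. This proves (1). Applying the same argument to $\Gamma_T$, whose limit set is $\{p\}$, proves (2).

For $t\geq 0$ the set $\{\rho\leq t\}$ is convex and invariant. The nearest point projection onto it is equivariant and $1$-Lipschitz, so it maps thin points to thin points. It sends the later points of a normal ray to the point of that ray where $\rho=t$. This proves (3).
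\end{proof}

\begin{lemma}\label{compactthick}
If $M_{\geq\epsilon}$ has a convex end, then there is a component $\Omega_0$ of $\Omega$ such that the thick points of $\pi(\Omega_0)$ have bounded image in $M$.
\end{lemma}

\begin{proof}
Let $U$ be an unbounded component of $M_{\geq\epsilon}\setminus K$ disjoint from the core, with $K$ compact. Let $\widetilde K\subset\B$ be the preimage of $K$, and choose $r>0$ with $\rho<r$ on $\widetilde K$. If a normal ray passes through a point $y$ with $d(y,\widetilde K)>r$, then it does not meet $\widetilde K$ after $y$. Indeed, it cannot do so within distance $r$ of $y$, and from then on $\rho\geq r$.

Choose $y_0\in\B$ lying over $U$ with $d(y_0,\widetilde K)>r$. Then $y_0\notin C$. Let $\Omega_0$ be the component containing $e(y_0)$. We claim that every thick point $x=\pi(\xi)$, $\xi\in\Omega_0$, satisfies $d(x,\widetilde K)\leq r$.

Suppose not. Join $e(y_0)$ to $\xi$ by a path in $\Omega_0$. By (H3) there is a corresponding path in each level set $\{\rho=t\}$. For large $t$ this path avoids $\widetilde K$, and it is thick by Lemma \ref{thick}(1). Now go from $y_0$ along its normal ray to the level $t$, follow this path, and descend to $x$ along $[x,\xi)$. By Lemma \ref{thick}(3) and the choice of $r$, the whole route is thick and avoids $\widetilde K$. So $x$ lies over $U$. This is impossible, since $x\in C$.
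\end{proof}

\begin{lemma}\label{rays}
Let $\Omega_0$ be as in Lemma \ref{compactthick} and fix $o\in\B$. There are finitely many parabolic fixed points $p_j$, possibly none, such that $\pi(\Omega_0)$ lies within a bounded distance of
$$
\Gamma o\ \cup\ \bigcup_j\Gamma\cdot[o,p_j).
$$
\end{lemma}

\begin{proof}
Put $\Sigma=\pi(\Omega_0)$; this set is connected. If it is contained in one tube there is nothing to prove, so assume that it is not. Choose a compact set $K'\subset\B$, containing $o$, whose translates cover the thick points of $\Sigma$. Let $T_1,\dots,T_m$ be the components of the thin set whose closures meet $K'$. Let the $p_j$ be the fixed points of those $T_j$ which are cusps.

The thick points of $\Sigma$ are within a bounded distance of $\Gamma o$. If $\Sigma$ meets a tube, it meets its boundary, so the tube is a translate of some $T_j$. Hence the points of $\Sigma$ in tubes are also within a bounded distance of $\Gamma o$.

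It remains to consider a point $x=\pi(\xi)$, $\xi\in\Omega_0$, in a cusp $T$ with fixed point $p$. There is a constant $R$, depending only on $n$, with two properties.
\begin{itemize}
\item[(a)] Every point of $C$ is within distance $R$ of a geodesic $(p,\lambda)$ with $\lambda\in\Lambda\setminus\{p\}$.
\item[(b)] For $\eta\in\Omega$, the point $\pi(\eta)$ is within distance $R$ of the geodesic $(p,\eta)$.
\end{itemize}
Property (a) follows from (H1), since ideal triangles are uniformly slim. Property (b) holds because the ray from $\pi(\eta)$ to $p$ lies in $C$, and so makes an angle at least $\pi/2$ with the normal ray.

Let $W$ be the set of $\eta\in\partial\B\setminus\{p\}$ for which $(p,\eta)$ meets the closed ball of radius $R$ about $x$. It is a continuous image of that ball, hence path connected. By (a) and (b) it contains $\xi$ and a point of $\Lambda$. Follow a path in $W$ from $\xi$ until it first meets $\Lambda$, at a point $\lambda\neq p$. Before that moment the path stays in $\Omega_0$. Its image under $\pi$ starts at $x$ and tends to $\lambda$, so it leaves $T$ by Lemma \ref{thick}(2). We obtain $\eta\in W\cap\Omega_0$ with
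$$
z:=\pi(\eta)\in\partial T.
$$
This is a thick point of $\Sigma$. Hence $z\in\gamma K'$, $T=\gamma T_j$ and $p=\gamma p_j$ for some $\gamma\in\Gamma$ and some $j$.

We claim that $d(x,[z,p))\leq 4R$. Choose points $x',z'\in(p,\eta)$ within distance $R$ of $x$ and $z$ respectively. Recall that the distance between two asymptotic rays does not increase. If $x'\in[z',p)$, then $x'$ is within distance $R$ of $[z,p)$, and the claim follows. Otherwise $x'\in[z',\eta)$, and $x'$ is within distance $R$ of a point $y$ on the normal ray $[z,\eta)$. Since $x\in C$,
$$
d(y,z)=\rho(y)\leq d(y,x)\leq 2R.
$$
So $d(x,z)\leq 4R$, and the claim follows again.

Finally, $[z,p)$ lies within distance $\operatorname{diam}K'$ of $\gamma[o,p_j)$.
\end{proof}

\begin{lemma}\label{cuspvolume}
Let $\sigma:[0,\infty)\to\B$ be a unit speed geodesic ray ending at the fixed point $p$ of a parabolic element $\gamma\in\Gamma$. For every $R>0$, the image in $M$ of the $R$-neighborhood of $\sigma$ has finite volume.
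\end{lemma}

\begin{proof}
Join $\sigma(0)$ to $\gamma\sigma(0)$ by a path of length $\ell$ in a horosphere at $p$. Since the curvature is at most $-1$, pushing this path toward $p$ gives $d(\sigma(t),\gamma\sigma(t))\leq\ell e^{-t}$. So at least $e^t/\ell$ distinct powers of $\gamma$ move $\sigma(t)$ by at most $1$.

Every point in the image of the ball of radius $R+1$ about $\sigma(t)$ therefore has at least $e^t/\ell$ preimages in the concentric ball of radius $R+2$. Thus this image has volume at most $ce^{-t}$, with $c$ independent of $t$. We sum over $t=0,1,2,\dots$.
\end{proof}

The theorem now follows by combining the lemmas.

\begin{proof}[Proof of Theorem \ref{conjecture}]
Let $\Omega_0$ be given by Lemma \ref{compactthick}. The shell $\{y\in E_0:\ 1<\rho(y)<2\}$ lies within distance $2$ of $\pi(\Omega_0)$. By Lemmas \ref{rays} and \ref{cuspvolume}, its image in $M$ has finite volume. Since $E_0$ is a component of the invariant set $\B\setminus C$, the quotient $E_0/\Gamma_0$ embeds in $M$. Hence $v(\Omega_0)<\infty$. By Theorem \ref{component}, $\Omega$ is connected and $\Gamma$ is geometrically finite.
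\end{proof}

\section{Examples}

\begin{example}\label{disc}
Theorems \ref{conjecture}--\ref{component} all fail for $n=1$. Take a hyperbolic torus with two geodesic boundary curves of equal length. Glue copies of it in a one-sided infinite chain, and attach a funnel along the remaining curve. The resulting complete surface $S$ has a convex end, which gives a compact component of $\Omega/\Gamma$. Its convex core has infinite area.
\end{example}

\begin{example}
Negative curvature alone is not sufficient in higher dimension either. The singly degenerate surface groups of Bers \cite{Bers} act on real hyperbolic $3$-space with $\Omega/\Gamma$ a closed surface, and they are not geometrically finite.
\end{example}

\begin{example}
For $n\geq 2$, the set $\Omega$ can be disconnected when no finiteness is assumed. Choose pairwise disjoint closed round caps $D_j^\pm\subset\partial\B$, $j\geq 1$, which avoid an equator and its two poles. Let their diameters tend to zero, and let their accumulation set be the whole equator. Let $\gamma_j$ be a loxodromic element which fixes the centers of $D_j^\pm$ and maps the complement of the interior of $D_j^-$ into the interior of $D_j^+$.

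Every nontrivial reduced word in the $\gamma_j$ sends fixed small neighborhoods of the poles into $\bigcup D_j^\pm$. So the $\gamma_j$ generate a discrete free group, and no nontrivial element has a fixed point in these neighborhoods. The limit set is the closure of the set of loxodromic fixed points. It therefore contains the equator and misses both poles. By Theorem \ref{component}, every component of $\Omega$ has infinite shell volume.
\end{example}

\section{Pseudoconvex domains in complete K\"ahler manifolds}

In \cite[\S 4]{NR}, Theorem \ref{Burns} is deduced from a finite volume theorem for domains with compact strictly pseudoconvex boundary in manifolds of dimension $n\geq 3$. For K\"ahler manifolds, Proposition \ref{counting} gives such a theorem for all $n\geq 2$. No bounded geometry is needed.

\begin{theorem}\label{kahler}
Let $(X,\omega)$ be a connected complete K\"ahler manifold of dimension $n\geq 2$, carrying a Hermitian holomorphic line bundle $L$ with $i\Theta(L)\geq\omega$. Let $U\subset X$ be a smoothly bounded domain, not necessarily relatively compact, whose boundary is nonempty, compact and strictly pseudoconvex. Then
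$$
\int_U\big(i\Theta(L)\big)^n<\infty.
$$
In particular $U$ has finite volume.
\end{theorem}

\begin{proof}
Choose a smooth function $r$ on $X$ and $\delta>0$ as follows: $U=\{r<0\}$, the set $\{|r|\leq 2\delta\}$ is compact, and on this set $r$ is strictly plurisubharmonic with $dr\neq 0$. Put $E=\{r>0\}$ and $Z=\{0<r<\delta\}$.

For $k\geq 1$ let $b_{X,k}$ and $b_{E,k}$ be the Bergman densities for $K_X\otimes L^k$. Each $L^k$ satisfies \eqref{positive}. So Lemma \ref{approximate} applies, with a fixed function of $r$ as $\chi$. Proposition \ref{counting} for the trivial group gives
\begin{equation}\label{powers}
\int_Ub_{X,k}\,dV\leq 8a^2\int_Zb_{E,k}\,dV,
\end{equation}
with $a$ independent of $k$.

We estimate the right hand side. Below, $c_1,c_2,\dots$ are positive constants independent of $k$ and of the point $x\in Z$. Using twice the Levi polynomial of $r$ at $x$ as the last coordinate, we get holomorphic coordinates $z=(z',z_n)$ centered at $x$ with
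$$
r(z)\geq r(x)+\re z_n+c_1|z|^2\qquad\mbox{for } |z'|,|z_n|\leq c_2.
$$
Choose also a holomorphic frame $e_L$ of $L$ there with $\big|\log|e_L|\big|\leq c_3|z|^2$. Since $\overline Z$ is compact, these choices can be made with uniform constants, and with $\omega$ uniformly comparable to the Euclidean metric.

Put $h=c_2k^{-1/2}$ and $\eta=\min\{h,\ r(x)+c_1h^2/4\}$. Then $E$ contains both the ball $\{|z'|\leq h,\ z_n=0\}$ and the set
$$
Y=\{h/2<|z'|<h,\ |z_n|<\eta\}.
$$
Write $s\in H(E)$ as $s=f\,dz_1\wedge\dots\wedge dz_n\otimes e_L^k$. On $Y$ and at the origin, $|s|$ and $|f|$ are uniformly comparable, because $kh^2$ is constant. We apply the mean value inequality first over spheres in $z'$, which is possible as $n\geq 2$, and then in $z_n$. This bounds $|f(0)|^2$ by the average of $|f|^2$ over $Y$. Hence
$$
b_{E,k}(x)\leq\frac{c_4}{h^{2n-2}\eta^2}\leq c_5k^{n-1}\left(k+\frac{1}{(r(x)+1/k)^2}\right).
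$$
Since $\int_0^\delta(t+1/k)^{-2}dt\leq k$, the right hand side of \eqref{powers} is at most $c_6k^n$.

On a complete K\"ahler manifold, condition \eqref{positive} implies the asymptotic formula
$$
\lim_{k\to\infty}k^{-n}b_{X,k}\,dV=\frac{1}{n!}\left(\frac{i\Theta(L)}{2\pi}\right)^n,
$$
uniformly on compact sets; see \cite[\S 6.1]{MM}. The theorem follows from \eqref{powers} and Fatou's lemma.
\end{proof}

\begin{remark}
The theorem applies with $L=K_X$ whenever $\mathrm{Ric}(\omega)\leq-\omega$. Strict pseudoconvexity cannot be weakened to pseudoconvexity. Indeed, let $X$ be the product of the surface $S$ of Example \ref{disc} with a compact hyperbolic curve, and let $U$ be the part lying over the interior of the convex core of $S$. Then $U$ has compact Levi-flat boundary and infinite volume.
\end{remark}

\end{document}
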